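\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cM}{\mathscr M}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\uu}{\mathbf u}
\newcommand{\ff}{\mathbf f}
\newcommand{\ww}{\mathbf w}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
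\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Beauville--Voisin conjecture and coisotropic subvarieties]{The Beauville--Voisin conjecture and coisotropic subvarieties for varieties of generalized Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beauville and Voisin conjectured that, on a projective hyperk\"ahler manifold, numerical and rational equivalence agree on polynomials in divisors and Chern classes. Voisin later proposed to include the coisotropic subvarieties whose leaves are constant cycle subvarieties. We prove the Beauville--Voisin conjecture for every projective deformation of a generalized Kummer variety, and we show that it remains true when arbitrary linear combinations of these coisotropic subvarieties are added.
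\end{abstract}
\maketitle

\section{Introduction}

The Chow ring of a projective K3 surface is infinite dimensional, but its most natural classes span a small subring \cite{BV}.

\begin{thm}[Beauville--Voisin]
On a projective K3 surface, all points lying on rational curves have the same class in $\CH_0$. The second Chern class and all products of two divisors are multiples of this class.
\end{thm}

We study the extension of this theorem to the following hyperk\"ahler manifolds.

\begin{defi}[\cite{B83}]
Let $A$ be an abelian surface and $n\geq2$. The \emph{generalized Kummer variety} $K_n(A)$ is the fibre over the origin of the summation map $A^{[n+1]}\to A$. A projective hyperk\"ahler manifold $X$ is of \emph{$\mathrm{Kum}^n$-type} if it is a deformation of $K_n(A)$. The translations by $A[n+1]$ deform to a group $\Gamma\simeq(\Z/(n+1))^4$ of automorphisms of $X$ \cite{HT}.
\end{defi}

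Polarized varieties of $\mathrm{Kum}^n$-type have four moduli. The very general one has Picard number one and does not come from an abelian surface.

The next conjecture was made by Beauville \cite{B07} for divisors, and by Voisin \cite{V08} in general. We state it for numerical equivalence, as in \cite{Fu}.

\begin{conj}[Beauville--Voisin]\label{conj:BV}
On a projective hyperk\"ahler manifold, a numerically trivial polynomial in divisors and in Chern classes of the tangent bundle is zero in the rational Chow ring.
\end{conj}

Voisin then found the higher dimensional counterpart of rational curves. Let $\dim X=2n$, and let $S_iX$ be the set of points whose orbit under rational equivalence has dimension at least $i$. We put
$$C^i(X):=\pair{\,[Z]\mid Z\subset S_iX \text{ a subvariety of codimension } i \text{ in } X\,}\subset \CH^i(X)_\Q .$$
By \cite[Theorem 1.3]{V16}, such a $Z$ is coisotropic and is rationally fibred in constant cycle subvarieties of dimension $i$. For example, $C^n(X)$ is spanned by the constant cycle Lagrangian subvarieties. The following is stated in \cite{V16} as a consequence of Conjecture 0.9 there.

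\begin{conj}[Voisin]\label{conj:V}
The cycle class map is injective on the subring generated by divisors and by $C^*(X)$. In particular it is injective on each $C^i(X)$.
\end{conj}

Conjecture \ref{conj:BV} was proved for $K_n(A)$ by Fu \cite{Fu}, and for Hilbert schemes of K3 surfaces by Maulik and Negu\c t \cite{MN}. Fu, Tian and Vial \cite{FTV,FV} refined the first result to a description of the motive of $K_n(A)$ as an algebra, and Lin \cite{Lin} constructed subvarieties of codimension $i$ in $S_iK_n(A)$. For deformations of $K_n(A)$, the case of divisors is known in the presence of a rational Lagrangian fibration (Rie{\ss} \cite{Ri}) and in dimension six (Floccari and Fu \cite{FF1}). Their cycles modulo homological equivalence are studied in \cite{FF2,WW}.

Our main result covers the whole deformation class, and it includes Voisin's subvarieties.

\begin{thm}\label{thm:main}
Let $X$ be a projective hyperk\"ahler manifold of $\mathrm{Kum}^n$-type. Let $R^*(X)\subset\CH^*(X)_\Q$ be the subring generated by the divisors, the Chern classes of $T_X$ and the $\Gamma$-invariant elements of $C^*(X)$. Then a cycle in
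$$R^*(X)+C^*(X)$$
is numerically trivial if and only if it is zero. In particular, for every $n$:
\begin{itemize}
\item[$(i)$] Conjecture \ref{conj:BV} holds for $X$;
\item[$(ii)$] the cycle class map is injective on $C^i(X)$ for all $i$.
\end{itemize}
If $n+1$ is prime, then $R^*(X)+C^*(X)$ is a ring, so that Conjecture \ref{conj:V} holds in full.
\end{thm}

No invariance under $\Gamma$ is assumed in $(ii)$. When $n+1$ is composite, one part of Conjecture \ref{conj:V} remains open: we do not treat products in which a non-invariant element of $C^*(X)$ is a factor.

The proof has two main ingredients. The first, as in \cite{Fu}, is O'Sullivan's theorem on cycles on abelian varieties, now applied to the intermediate Jacobian $J^3(X)$. We derive from it a vanishing lemma for coisotropic cycles in Section \ref{sect:OS}. The second is a deformation of the derived category of an abelian surface, on which the very general $X$ becomes a moduli space (Section \ref{sect:NC}). The idea of this construction belongs to Bayer, Perry, Pertusi and Zhao; see \cite[Example 3.20]{Pt} and \cite[Example 5.10]{BMS}. Extensions of stable objects give Lagrangian correspondences between different moduli spaces. The vanishing lemma controls these correspondences, and they in turn produce all tautological classes. Theorem \ref{thm:main} is deduced in Section \ref{sect:proof} from two propositions, which are proved in Sections \ref{sect:inv}--\ref{sect:ab}.

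\smallskip
\noindent\textbf{Convention:} We work over $\C$ and put $N=n+1$. From now on Chow groups, motives and cohomology have complex coefficients. Tensor products follow the Koszul sign rule. Identities involving a twisted universal family are checked after pull-back to a Brauer--Severi variety. The symbol $\Res$ denotes the coefficient of $z^{-1}$ in a Laurent series in $z^{-1}$.

\section{O'Sullivan's result and a vanishing lemma}\label{sect:OS}

Let $J$ be an abelian variety, and let $\cM(J)$ be the pseudo-abelian rigid tensor category of Chow motives generated by $\h(J)$. Homological and numerical equivalence agree on it, by Lieberman's theorem. The quotient is the category of representations of a reductive group $\tilde G$. Let $G\subset \tilde G$ be the kernel of the Tate character.

\begin{thm}[O'Sullivan \cite{OS}, Kimura \cite{Ki}]
The functor $H^*\colon\cM(J)\to\operatorname{Rep}\tilde G$ has a tensor right inverse $s$ with $s(H^*(J^m))=\h(J^m)$. The cycles on $J^m$ in its image are the symmetrically distinguished ones; they include symmetric divisors and graphs of homomorphisms. Every $M\in\cM(J)$ has a \emph{marking}, that is, an isomorphism $M\simeq s(H^*(M))$ inducing the identity in cohomology.
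\end{thm}

We use this result in a form which also goes back to \cite{OS}. For a smooth projective variety $Y$, put
$$\sH(Y):=\Hom\bigl(\mathbf 1,\h(Y)\otimes s(\C[\tilde G])\bigr)=\bigoplus_{E\text{ irreducible}}E\otimes\Hom(s(E),\h(Y)).$$
This is a graded commutative algebra with an action of $G$, graded by the weight of $E$. It has pull-backs, push-forwards and a realization map to $H^*(Y)$, and
$$\CH^p(Y)=\sH^{2p}(Y)^G.$$
Let $\sR=\bigoplus_{j\in\Z}\sR_j$ be its value on a point. Then $\sR^G=\C$ and $\sR=\C\oplus\m$, where the kernel $\m$ of the realization is a $G$-stable ideal.

A marking of $\h(Y)$ identifies $\sH(Y\times Y')$ with $H^*(Y)\otimes\sH(Y')$. In particular $\sH(Y)=H^*(Y)\otimes \sR$, and the cycle class map is reduction modulo $\m$. An element, or an $\sR$-multilinear map, is called \emph{constant} if it is extended from $\C$. A constant cycle which is homologically trivial is zero. We also have
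\begin{equation}\label{eq:codim}
\bigl(H^j(J^m)\otimes\sH^i(Y)\bigr)^G\subset\CH^{(i+j)/2}(J^m\times Y).
\end{equation}

\begin{lemma}\label{lem:nak}
$(i)$ A finitely generated $G$-stable graded ideal $\mathfrak a\subset\sR$ with $\mathfrak a=\mathfrak a\m$ is zero.

$(ii)$ Let $\sR'=\C\oplus\m'$ be a finitely generated $G$-stable graded subalgebra of $\sR$, and $E$ a finite dimensional representation of $G$. Then $(E\otimes\m'^k)^G=0$ for $k\gg0$. In particular, every element of $1+(\End E\otimes\m)^G$ is invertible.
\end{lemma}
\begin{proof}
$(i)$ By Nakayama's lemma the annihilator of $\mathfrak a$ meets $1+\m$. It is $G$-stable, so it contains the invariant component of such an element, which is $1$.

$(ii)$ Write $\sR'$ as a quotient of the free graded commutative algebra $S$ on a finite dimensional subrepresentation of $\m'$. The module $(E\otimes S)^G$ is finite over $S^G$, and the invariants of positive polynomial degree map to $\m^G=0$.
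\end{proof}

Assume now that $J$ is isogenous to $J^3(X)$, with $X$ of $\mathrm{Kum}^n$-type. Let $T\subset H^2(X)$ be the transcendental part, and let $\g$ be the orthogonal Lie algebra of the sum of $T$ and a hyperbolic plane. It contains $\so(T)$, a grading operator, and operators $L_\gamma$ of degree $2$ for $\gamma\in T$. It acts on $H^*(X)$, with $L_\gamma$ the cup product and with the grading centred at zero; the Weil operator lies in $\so(T)$ \cite{LL,Ve}.

By \cite{OG,M23}, $H^3(X)$ is the spin representation of $\so(H^2(X))$, and $J$ is a Weil fourfold of discriminant one. The Hodge conjecture holds for all powers of such a fourfold \cite[Theorem 1.3]{Fl}. So $G$ is the Hodge group, and $G\subset\Spin(T)$. Thus every finite dimensional $\g$-module is a graded representation of $G$.

\begin{lemma}\label{lem:van}
Let $E$ be a finite dimensional $\g$-module and $c\in(E\otimes\m)^G$. Let $\mathfrak a\subset\sR$ be the ideal generated by the coefficients of $c$.

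$(i)$ Suppose that $c$ has total degree $-2k\leq0$, and that $L_\gamma^{k+1}c\in E\otimes\mathfrak a\m$ for all isotropic $\gamma\in T$. Then $c=0$.

$(ii)$ Suppose that $c$ has total degree $2$ and is killed by all $L_\gamma$. Then $c\in E_1\otimes\sR_1$.
\end{lemma}
\begin{proof}
Let $E'$ be the common kernel of the $L_\gamma^{k+1}$, with $\gamma$ isotropic. Consider a vector of weight $(\mu_1,\mu_2,\dots)$ for $\so(T)$ in the part $E'_d$ of degree $d$. For the $\mathfrak{sl}_2$-triples attached to the isotropic weight vectors of $T$, its weights are $d/2\pm\mu_i$. These must be integers $\geq-k$. With $j=d+2k$, we get $|\mu_i|\leq j/2$ and $\mu_i\equiv j/2$ modulo $\Z$.

Now $H^1(J)$ contains the spin representation of $\so(T)$, or both half-spin representations, and its tensor square contains all exterior powers of $T$. Taking Cartan products, we see that every irreducible constituent of $E'_d$ occurs in $H^1(J)^{\otimes j}\subset H^j(J^j)$. By \eqref{eq:codim}, $(H^j(J^j)\otimes\m_{2p-j})^G$ consists of homologically trivial cycles of codimension $p$. It vanishes for $p=0$. For $p=1$ it lies in $\operatorname{Pic}^0(J^j)\otimes\C$, so it vanishes unless $j=1$. Taking $k=0$, this proves $(ii)$.

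For $(i)$, write $E=E'\oplus E''$ as graded representations of $G$. We have just shown that the component of $c$ in $E'\otimes\m$ is zero. The operators $L_\gamma^{k+1}$ are jointly injective on $E''$, so $c\in E''\otimes\mathfrak a\m$. Hence $\mathfrak a=\mathfrak a\m$, and Lemma \ref{lem:nak} applies.
\end{proof}

\begin{lemma}\label{lem:points}
Let $Y$ be smooth and projective. A $G$-equivariant map $T\to\sH^2(Y)$ which vanishes at every point of a dense open subset of $Y$ is zero.
\end{lemma}
\begin{proof}
Since $T\simeq T^*$ occurs in $H^2(J)$, the map is a cycle in $\CH^2(J\times Y)$. It vanishes on the general fibre over $Y$. By Bloch--Srinivas \cite{BS} it is pushed forward from $(T\otimes\sH^0(D))^G\subset\CH^1(J\times D)$, where $D$ resolves a divisor of $Y$. For each component of $D$, this group is the intersection of $T$ with the span of $\operatorname{NS}(J)$, which is zero.
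\end{proof}

\section{Noncommutative abelian surfaces}\label{sect:NC}

Fix a deformation class of polarized varieties of $\mathrm{Kum}^n$-type, with primitive polarization $h$. For an abelian surface $A$, let $\Lambda=H^*(A)$, with the Mukai pairing $\pair{x,y}=-\int x^\vee y$. Here $\vee$ acts by $(\sqrt{-1})^{j}$ in degree $j$. The space $H_1(A\times\hat A)=H_1(A)\oplus H^1(A)$ acts on $\Lambda$ by Clifford multiplication.

We use the following facts from \cite[\S15]{Br} and \cite{MYY,Y01,Y16}. Every suitably oriented positive plane in $H^*_{\rm alg}(A,\mathbf R)$ defines a stability condition $\sigma$, whose central charge $Z$ is the orthogonal projection. Stable objects of class $g$ form a smooth space of dimension $g^2+2\geq2$. Suppose that $w$ is primitive, $w^2\geq6$, and there is no strictly semistable object of class $w$. Then $M_\sigma(w)$ is a projective symplectic manifold. Its Albanese fibre is of generalized Kummer type, with second cohomology $w^\perp$. The line orthogonal to $w$ in the plane defines an ample determinant class.

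\begin{lemma}\label{lem:special}
There are an oriented positive definite lattice $\Pi$ of rank two and a primitive $v_0\in\Pi$ with the following property. Let $\Sigma\subset\Pi$ be a finite set of primitive vectors. Then there are abelian surfaces $A$ of Picard number one and arbitrarily large degree, and primitive embeddings $\Pi\subset H^*_{\rm alg}(A,\Z)$, such that for the stability condition $\sigma$ defined by $\Pi$:
\begin{itemize}
\item no class in $\Sigma$ is represented by a strictly semistable object;
\item $M_\sigma(v_0)=\hat A\times A^{[N]}$, and $K_n(A)$, polarized by $\Pi\cap v_0^\perp$, lies in the given deformation class.
\end{itemize}
\end{lemma}
\begin{proof}
Write $h=a\eta-b\delta$ in $H^2(A,\Z)\oplus\Z\delta$, where $\delta^2=-2N$ and $a$ is the divisibility of $h$. Add to $b$ a large multiple of $a^2$, and replace $\eta$ by a primitive vector so that $h^2$ is unchanged. The class of $h/a$ in the discriminant group is also unchanged. By Eichler's criterion and \cite[Theorem 1.4]{M23}, we stay in the same monodromy orbit. This orbit determines the polarized deformation class \cite[\S7]{M11}.

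Choose $A$ with $\operatorname{NS}(A)=\Z\eta$ and $\eta$ ample. Let $v_0=(1,0,-N)$, and let $\Pi$ be the saturation of $\Z v_0\oplus\Z h$. There are finitely many possibilities for the oriented pair $(\Pi,v_0)$, so one of them occurs for infinitely many $b$.

Suppose that the plane of a stability condition contains a primitive vector $w$, and that $g$ is the class of a stable factor of a strictly semistable object of class $w$. Then $\lambda=w^2g-\pair{g,w}w$ is a nonzero integral vector orthogonal to the plane, and $\lambda^2\geq-(w^2)^3$. The orthogonal of $\Pi$ in $H^*_{\rm alg}(A,\Z)$ has rank one, and its discriminant tends to infinity with $b$. This gives the first assertion.

For the second, consider the planes spanned by $v_0$ and $\eta-t\delta$, for $0<t\leq b/a$. Small $t$ corresponds to the Gieseker chamber. If $\lambda=p\eta-q\delta$, with $p>0$, is orthogonal to one of these planes, then the integer $r=aq-pb$ satisfies $2Nbr\geq ph^2>0$. Hence
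$$a^2\lambda^2=p^2h^2-4Npbr-2Nr^2\leq-2Nb .$$
So no wall for $v_0$ is met when $b$ is large.
\end{proof}

From now on $\Sigma$ contains $v_0$ and consists of vectors of square at least $6$.

\begin{prop}\label{prop:NC}
If the degree of $A$ is large, there are a smooth pointed fourfold $(B,0)$ and a smooth proper $B$-linear category $\cA$, with fibrewise Serre functor $[2]$ and $\cA_0=D^b(A)$, such that:
\begin{itemize}
\item[$(i)$] the group of autoequivalences $(A\times\hat A)\rtimes\{\pm1\}$ deforms to $J\rtimes\pair\iota$, where $J\to B$ is an abelian scheme;
\item[$(ii)$] for $w\in\Sigma$, the space $M_\sigma(w)$ deforms to a smooth projective family $M_w\to B$, open in the moduli space of simple objects of $\cA$;
\item[$(iii)$] the Albanese fibres of $M_{v_0}$ dominate the given polarized moduli space.
\end{itemize}
\end{prop}
\begin{proof}
We freely replace $B$ by \'etale neighbourhoods of $0$. The category $D^b([A/\pm1])$ is that of the Kummer surface \cite{BKR}. Tensoring by the sign character is an involution $\tau$ of it, whose equivariant category is $D^b(A)$ \cite{El}.

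Let $\Xi$ be the saturation of the image of $\Pi^\perp\subset H^{\rm ev}(A,\Z)$ under induction. It is fixed by $\tau$, has signature $(2,4)$ and contains the transcendental lattice. It contains no algebraic $(-2)$-class, as the degree of $A$ is large. Its orthogonal has signature $(2,16)$, and its discriminant group has at most six generators. Thus $\Xi^\perp=U\oplus\Xi'$ with $U$ a hyperbolic plane \cite[1.13.5]{Ni}. Passing to a Fourier--Mukai partner $S_0$ and applying spherical twists, we may assume that $U=H^0\oplus H^4$ and that $\Xi'$ contains an ample class. Let $S\to B$ be a versal family of $\Xi'$-polarized K3 surfaces through $S_0$.

We use Mukai's smoothness argument twice, for the moduli spaces of complexes of \cite{Li}. The trace of the obstruction to deforming a complex is the obstruction to deforming its determinant. It therefore vanishes along $B$ for complexes with class in $\Xi^\perp$.

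First, the simple objects $\tau(\mathscr O_x)$ and $\tau(\mathscr O)$ deform. The former sweep out a deformation $S'$ of $S_0$, and the latter normalizes a universal family. So $\tau$ extends to an equivalence $D^b(S')\simeq D^b(S)$. It is the identity on $\Xi$, hence $S'\simeq S$ by local Torelli. Since $HH^1(S_0)=0$, the isomorphism $\tau^2\simeq\mathrm{id}$ extends. The obstruction to a coherent action lies in $H^3(\Z/2,\mathscr O_B^*)=\{\pm1\}$ (see \cite[\S3]{BP}) and vanishes at $0$. Let $\cA$ be the equivariant category, and $\iota$ the twist of linearizations by the sign. As $\tau$ fixes the $2$-form, the Serre functor is $[2]$.

Second, for a simple object $E$ of $\cA$, the trace on $S$ is injective on the line $\Ext^2_{\cA}(E,E)$. So the moduli space is smooth over $B$ along $M_\sigma(w)$. The ample determinant line bundle comes from a class in $\Xi^\perp$, so a power of it extends. Grothendieck's existence theorem and Artin approximation now give $(ii)$.

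The fibres of the group space of autoequivalences are smooth, with Lie algebra $HH^1(\cA_b)$. By the Calabi--Yau property this is a Hochschild homology group, so its dimension is constant \cite[\S3]{Pe}, equal to $4$. The identity component is therefore smooth over $B$ \cite[VI$_{\rm B}$, \S4]{SGA3}. Its formal completion along $A\times\hat A$ is finite over that of $M_{v_0}$, by an orbit map. It is thus projective, and $(i)$ follows in the same way as $(ii)$.

Finally, the universal complex gives a morphism of variations of Hodge structure from $\Xi_\Q$ to the primitive second cohomology of the Albanese fibres of $M_{v_0}$. It is an isomorphism at $0$. This proves $(iii)$.
\end{proof}

We now fix a very general point of $B$ close to $0$, and write $\cA$, $J$, $M_w$ for the fibres there. Cohomology is identified with that of the central fibre. Let $X_w\subset M_w$ be an Albanese fibre stable under $\iota$, and $\Gamma_w\subset J$ its stabilizer. Then $M_w=(J\times X_w)/\Gamma_w$. Torsion translations act trivially on $\h(J)$, so
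\begin{equation}\label{eq:split}
\sH(M_w)=H^*(J)\otimes\sH(X_w)^{\Gamma_w}.
\end{equation}
Let $\xi\in H^1(J)\otimes\End\Lambda$ be Clifford multiplication. The next lemma provides a Chern character for $\cA$.

\begin{lemma}\label{lem:u}
The group $G$ acts on $\Lambda$. To each family $E$ of objects of $\cA$ over a smooth projective variety $Y$ one can attach
$$\uu(E)=\textstyle\sum_{i\in\frac12\Z_{\geq0}}\uu_i(E),\qquad \uu_i(E)\in(\Lambda\otimes\sH^{2i}(Y))^G,$$
with $\uu_0$ the class of the objects, such that:
\begin{itemize}
\item[$(a)$] $\uu$ is additive, commutes with pull-back, and is multiplied by $e^z$ when $E$ is twisted by a line bundle of class $z$;
\item[$(b)$] $\ch\RHom(E,E')=-\pair{\uu(E)^\vee,\uu(E')}$, where $\vee$ acts on $\sH(Y)$;
\item[$(c)$] the family of translates over $J\times Y$ has class $e^\xi\uu(E)$, up to twist;
\item[$(d)$] $\uu_i(\iota E)=(-1)^{2i}\uu_i(E)$;
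\item[$(e)$] if $Y$ is a point, then $\uu_i=0$ for $i>1$.
\end{itemize}
\end{lemma}
\begin{proof}
The universal autoequivalence induces an equivalence between $D^b(A\times\hat A)$ and $D^b(A\times A)$ \cite{Or}. This is an open condition. So endofunctors of $\cA$ correspond to twisted complexes on $J$, and composition corresponds to convolution.

Choose $F\in M_{v_0}$ with $\iota F\simeq F$. This is possible because the fixed locus is smooth over $B$ and nonempty over $0$. Let $\mathscr P(E)$ be the complex on $J\times Y$ corresponding to $E\otimes\RHom(F,-)$. The rank of $\mathscr P(F)$ is $\chi=-2N$. We untwist Chern characters by a root of $\det\mathscr P(F)$, and write $P(E)$ for that of $\mathscr P(E)$. On Chern characters, convolution is push-forward along addition, after multiplying by the exponential of a divisor on $J^2$. This divisor is $\iota$-invariant, hence symmetric, so the product is constant. The algebra structure on $H^*(J)$ is that of $\End\Lambda$, as one sees at $0$.

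The element $p=P(F)/\chi\in(\End\Lambda\otimes\sR)^G$ is an idempotent, and $P(E)p=P(E)$. Its reduction $p_0$ is the orthogonal projector onto $v_0$. So $G$ acts on $\Lambda\simeq(\End\Lambda)p_0$. By Lemma \ref{lem:nak}, $g=pp_0+(1-p)(1-p_0)$ is invertible, and $p=gp_0g^{-1}$. Therefore
$$P(E)=\uu(E)\otimes\lambda,\qquad \uu(E):=\chi^{-1}P(E)gv_0,$$
for a fixed $\lambda\in(\Lambda^*\otimes\sR)^G$. Property $(a)$ is clear, and $(d)$ follows from $\iota F\simeq F$. Translation acts by convolution with the diagonal of $J$, which is constant and equals $e^\xi$ up to twist. This gives $(c)$.

For $(b)$, apply Riemann--Roch on $J$ to
$$\RHom(\mathscr P(E),\mathscr P(E'))=\RHom(E,E')\otimes\RHom(F,F).$$
The Mukai pairing of $H^*(J)=\Lambda\otimes\Lambda^*$ is the product of those of the factors. We obtain $(b)$ up to a factor which depends only on $\lambda$. This factor lies in $\sR^G=\C$, and it is $1$ in cohomology.

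Finally, $\xi v_0$ embeds $\Lambda^{\rm odd}$ in $H^1(J)\simeq H^7(J)$, and $\xi^2v_0$ embeds $v_0^\perp\subset\Lambda^{\rm ev}$ in $H^2(J)\simeq H^6(J)$. By \eqref{eq:codim} and the structure of $\CH^0$ and $\CH^1$, the components of negative degree vanish and $\uu_0$ is constant. Property $(e)$ holds because $\CH^p(J)=0$ for $p>4$.
\end{proof}

For $0\neq w\in\Pi$, consider a formal vector $u=w+u_{1/2}+u_1+\cdots$. Here $u_i$ has degree $i$, and lies in $\Lambda^{\rm ev}$ or $\Lambda^{\rm odd}$ according to the parity of $2i$. Let $\DD_w$ be the graded algebra of polynomial functions of $u$ which are invariant under the twists $u\mapsto e^zu$, with $z$ of degree one. It is generated by the components of
$$\bar u=\exp\bigl(-\pair{w,u_1}/w^2\bigr)\,u .$$
For $w\in\Sigma$, the universal family defines a homomorphism $\DD_w\to\sH(M_w)$, $f\mapsto f(\uu)$.

\begin{thm}[Markman {\cite[Lemma 4]{M02}}]\label{thm:markman}
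Let $\mathscr E$ be a perfect complex of amplitude $[0,2]$ and rank $2-m$ on a smooth variety, with $m$ even. Suppose that $\mathscr H^2(\mathscr E)$ and $\mathscr H^0(\mathscr E^\vee)$ are line bundles on a smooth subvariety $Z$ of codimension $m$. Then $[Z]=c_m(-\mathscr E)$ in the Chow ring.
\end{thm}

This applies to the complex $\RHom$ on $M_w\times M_w$ and to the diagonal, since the hypotheses hold over $0$ and persist nearby. By Lemma \ref{lem:u}$(b)$ the diagonal comes from $\DD_w\otimes\DD_w$. Hence $\h(M_w)\in\cM(J)$, and $\DD_w\to H^*(M_w)$ is surjective. In particular $H^3(X_{v_0})\simeq\Lambda^{\rm odd}\simeq H^1(J)$, so $J$ is isogenous to $J^3(X_{v_0})$. Thus all of Section \ref{sect:OS} applies, with $T=\Pi^\perp\subset\Lambda^{\rm ev}$, and $G$ fixes $\Pi$.

The restriction of $\uu_{1/2}$ to $X_w$ is a divisor class on $J\times X_w$. It is pulled back from $J$, because $X_w$ is simply connected. By $(d)$ it is therefore zero. By $(c)$ we have, in the decomposition \eqref{eq:split},
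\begin{equation}\label{eq:u1}
\uu_{1/2}=\xi w,\qquad \pair{\gamma,\uu_1}=\tfrac12\pair{\gamma,\xi^2w}+\pair{\gamma,\uu_1}|_{X_w}\quad(\gamma\in w^\perp).
\end{equation}
For $\gamma\in T$, the two summands make $H^*(J)$ and $H_w:=H^*(X_w)^{\Gamma_w}$ into $\g$-modules. For $H^*(J)$ this is the action attached to a Clifford module, see \cite{KSV}. The period in $T$ maps to symplectic forms on $J$ and on $X_w$. So in both cases the action of $G$ is the one induced by $G\subset\Spin(T)$.

For $a\in H_1(J)$, let $Q_a$ be the odd derivation of $\DD_w$ given by $u_i\mapsto a\cdot u_{i-1/2}$. The $Q_a$ and the multiplications by components of $u_{1/2}$ generate a finite dimensional Clifford algebra $\cC$. By $(c)$ and \eqref{eq:u1}, the map $\DD_w\to\sH(M_w)$ is $\cC$-linear, where $\cC$ acts on the factor $H^*(J)$ by contractions and cup products.

\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

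Let $X$ be any projective variety of $\mathrm{Kum}^n$-type, $h$ an ample class and $J=J^3(X)$. We need two propositions, whose proofs are postponed. The first is condition $(\star)$ of \cite{FV} for the invariant part of the motive.

\begin{prop}\label{prop:inv}
The motive $\h(X)^\Gamma$ lies in $\cM(J)$. It has a marking for which the product and the Chern classes of $T_X$ are constant.
\end{prop}

\begin{prop}\label{prop:ab}
The motive $\h(X)$ lies in $\cM(J)$.
\end{prop}

Complete the marking of $\h(X)^\Gamma$ by any marking of its complement. Then $H^*(X)^\Gamma$ is a subalgebra of $\sH(X)$. It contains $T$, and it contains $\CH^1(X)$, since this group injects into cohomology.

\begin{lemma}\label{lem:coiso}
For $z\in C^i(X)$ and $\gamma\in T$ isotropic, $\gamma^{n-i+1}z=0$ in $\sH(X)$.
\end{lemma}
\begin{proof}
Put $m=n-i+1$, and let $q\in\operatorname{Sym}^2T$ be dual to the Beauville--Bogomolov form. There is a polynomial $y=\sum_jc_jh^{i-2j}q^j$ with $c_0=1$ such that $\gamma^my\in\operatorname{Sym}^{n+1}H^2(X)$ is harmonic for all isotropic $\gamma\in T$ (compare \cite[Theorem 1.7]{V16}). Indeed, harmonicity is the recursion
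$$2(j+1)(2j+2m+\dim T)\,c_{j+1}=-(i-2j)(i-2j-1)\pair{h,h}\,c_j .$$
Harmonic polynomials of degree $n+1$ vanish in $H^*(X)$ \cite{Ve}. By Proposition \ref{prop:inv}, $\gamma^my=0$ in $\sH(X)$. Note that $y$ is $G$-invariant, so $y\in\CH^i(X)$.

Let $Z\subset S_iX$ have codimension $i$. By \cite[Theorem 1.3]{V16} there are a resolution $\nu\colon\tilde Z\to X$ of $Z$ and a morphism $\pi\colon\tilde Z\to Y$ onto a smooth projective variety, whose general fibres map to constant cycle subvarieties of dimension $i$. By Mumford's theorem, $T$ restricts to zero in the cohomology of these fibres. So the degree $c$ of $y$ on a fibre equals that of $h^i$, and is positive.

Put $\beta_\gamma=c^{-1}\pi_*\nu^*(\gamma y)$ for $\gamma\in T$. The value of $\gamma$ at a point of $X$ depends only on the class of that point in $\CH_0(X)$. Hence $\nu^*\gamma$ and $\pi^*\beta_\gamma$ agree at a general point of $\tilde Z$. By Lemma \ref{lem:points} they are equal. For $\gamma$ isotropic we get
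$$c\,\beta_\gamma^m=\pi_*\nu^*(\gamma^my)=0,\qquad\text{so}\qquad\gamma^m[Z]=\nu_*\pi^*\beta_\gamma^m=0.\qedhere$$
\end{proof}

We now prove the theorem. By Proposition \ref{prop:ab}, numerical and homological equivalence agree on $X$.

Let $z\in C^i(X)$ be homologically trivial, and let $\mathfrak a$ be the ideal of its coefficients. Multiplication by $\gamma$ on $\sH(X)$ is congruent to $L_\gamma$ modulo $\m$. So Lemma \ref{lem:coiso} gives $L_\gamma^{n-i+1}z\in H^*(X)\otimes\mathfrak a\m$. The centred degree of $z$ is $-2(n-i)$, and Lemma \ref{lem:van}$(i)$ shows that $z=0$. This proves $(ii)$.

Let $z\in C^i(X)^\Gamma$, and let $z^0$ be the constant lift of its cohomology class. Then $z-z^0$ is killed by $L_\gamma^{n-i+1}$ for $\gamma$ isotropic, so $z=z^0$ by the same lemma. Together with Proposition \ref{prop:inv}, this shows that every element of $R^*(X)$ is constant and $\Gamma$-invariant.

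Suppose now that $r+z$ is homologically trivial, with $r\in R^*(X)$ and $z\in C^*(X)$. Let $\bar z$ be the average of $z$ over $\Gamma$. Both $r+\bar z\in R^*(X)$ and $z-\bar z\in C^*(X)$ are homologically trivial, hence zero. So $r+z=0$.

Finally, let $N$ be prime. The non-invariant cohomology is then concentrated in degree $2n$ \cite{GS}, so it is a trivial $\g$-module. Thus $\Gamma$ acts trivially on $\CH^j(X)$ for $j\neq n$. It follows that $C^j(X)\subset R^j(X)$ for $j\neq n$, and that $rz=r\bar z\in R^*(X)$ for $r\in R^{>0}(X)$ and $z\in C^n(X)$. If $Z$ is a constant cycle Lagrangian subvariety, then $z\cdot[Z]$ is proportional to $h^n\cdot[Z]\in R^*(X)$. Hence $R^*(X)+C^*(X)$ is a ring. This proves Theorem \ref{thm:main}, granting the two propositions.

\section{The proof of Proposition \ref{prop:inv}}\label{sect:inv}

It suffices to prove Propositions \ref{prop:inv} and \ref{prop:ab} for the very general member of each polarized family. Indeed, the intermediate Jacobians form an abelian scheme. Both statements assert that certain cycles exist and satisfy certain identities, some of them being symmetrically distinguished cycles on powers of $J$. All of this is preserved by specialization. For symmetrically distinguished cycles this follows from their definition \cite{OS}, because numerical equivalence on abelian varieties is homological. We therefore work in the setting of Section \ref{sect:NC}, with $X=X_{v_0}$. The set $\Sigma$ will be chosen below.

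\subsection*{Extensions}
For $v,w\in\Pi$ with $\det(v,w)>0$, we normalize shifts so that the phase of $w$ exceeds that of $v$ by less than one. Then $\RHom(F,E)$ has amplitude $[1,2]$ for $(E,F)\in M_v\times M_w$.

\begin{lemma}\label{lem:stable}
For $v\in\Pi$ primitive and $k\in\Z$, there is a constant $d(v,k)>0$, independent of $A$, with the following property. Suppose that $v,w,v+w\in\Sigma$, that $\pair{v,w}=k$, and that $\det(v,w)\geq d(v,k)$. Then for $F$ in a dense open subset of $M_w$, every non-split extension $E\to E'\to F$ with $E\in M_v$ has $E'\in M_{v+w}$.
\end{lemma}
\begin{proof}
The space of extensions is proper over $M_w$, and $M_{v+w}$ is open. So it suffices to work on $A$.

Suppose that $E'$ is not stable, and let $g_1,\dots,g_s$, $s\geq2$, be the classes of its stable factors. Then $Z(g_i)=a_iv+b_iw$, with $a_i,b_i\geq0$ and $\sum a_i=\sum b_i=1$. If some $b_i$ were zero, $E'$ would have a stable quotient of the same phase as $E$. The map from $E$ to this quotient would be an isomorphism, and the extension would split. So all $b_i$ are positive.

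Let $\nu$ generate $\Pi\cap v^\perp$, with $y=\pair{w,\nu}>0$. The $y_i=\pair{g_i,\nu}$ are positive integers with sum $y$, so $\sum y_i^2\leq y^2-(s-1)y$. Since $g_i^2\leq Z(g_i)^2$, we get
$$\sum_i(g_i^2+2)\leq w^2-\frac{(s-1)y}{\nu^2}+2s+\frac{(v^2+|k|)^2}{v^2}.$$
For $y$ large, this is less than $\dim M_w-\dim M_v$.

If a general $F$ admitted such an extension, we could spread out $E$ and the stable factors over a variety dominating $M_w$. Mukai's $2$-form is additive in exact triangles, being induced by $\ch_2$. The symplectic form of $M_w$ would then have rank at most $\dim M_v+\sum(g_i^2+2)$, a contradiction.
\end{proof}

Call $(v,w)$ \emph{admissible} if $v$, $w$, $v+w$ are primitive and $\det(v,w)\geq d(v,k)$, where $k=\pair{v,w}$. We enlarge $d(v,k)$ so that this forces $w^2\geq 6$ and $(v+w)^2\geq6$.

For formal vectors $u=v+\cdots$ and $u'=w+\cdots$, let $c_z(u',u)=z^k+c_1z^{k-1}+\cdots$ be the Chern series attached to the Chern character $\pair{u'^\vee,u}$. Define $V\colon\DD_{v+w}\to\DD_v\otimes\DD_w$ and $V_w\colon\DD_{v+w}\to\DD_v$ by
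$$Vf(u,u')=\Res\frac{f(e^zu+u')}{c_z(u',u)},\qquad V_wf(u)=Vf(u,w).$$
Residues of this kind are familiar from Hecke operators on surfaces; see \cite{Ne}.

\begin{lemma}\label{lem:hecke}
Let $(v,w)$ be admissible, with $v,w,v+w\in\Sigma$. There is a correspondence
$$\sT_{v,w}\colon\sH(M_{v+w})\to\sH(M_v)\otimes_\sR\sH(M_w),$$
of degree zero for the centred gradings, with two properties. For $\gamma\in T$, it intertwines multiplication by $\pair{\gamma,\uu_1}$ with the sum of the corresponding multiplications on the two factors. For every zero-cycle $\epsilon$ on $M_w$ and every $f\in\DD_{v+w}$,
$$(1\otimes\epsilon)\,\sT_{v,w}(f(\uu))=(1\otimes\epsilon)\,Vf(\uu,\uu').$$
\end{lemma}
\begin{proof}
Write $\RHom(F,E)[1]$ as a complex $K^0\to K^1$ of twisted vector bundles. The space of non-split extensions is the zero locus of a section of $K^1(1)$ on $\mathbf P(K^0)$. Its localized Euler class has dimension $v^2+w^2+k+3$, which is half that of $M_v\times M_w\times M_{v+w}$. Over the open set of Lemma \ref{lem:stable}, represent this class by a combination of subvarieties. Push them forward to the triple product and take closures. This defines $\sT_{v,w}$.

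At the general point of each subvariety we have $\uu(E')=\uu(E)+\uu(F)$. Lemma \ref{lem:points}, applied to a smooth projective model, gives the first property.

For the second, we may move $\epsilon$ and assume that it is a general point $F$. Over $F$, the universal extension has class $e^z\uu+\uu(F)$, where $z$ is the hyperplane class. The push-forward of $z^j$ times the Euler class is $\Res z^j/c_z$, by Lemma \ref{lem:u}$(b)$.
\end{proof}

A \emph{chain from $v$} is a sequence $\ww=(w_1,\dots,w_r)$, $r\geq0$, such that each pair $(v+w_1+\dots+w_{i-1},w_i)$ is admissible. It defines a finite dimensional graded subspace
$$W(\ww):=\text{the span of }\ \cC\,V_{w_1}\,\cC\,V_{w_2}\cdots V_{w_r}\,\cC\cdot1\ \subset\DD_v .$$
Call a subset of a vector space closed if it meets every finite dimensional subspace in a Zariski closed set. The following statement is purely algebraic, and is proved in the next section.

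\begin{prop}\label{prop:dense}
For every primitive $v\in\Pi$, the union of the $W(\ww)$ is dense in $\DD_v$.
\end{prop}

\subsection*{Choice of the moduli spaces}
A \emph{diagram} is a finite set of admissible pairs $(v,w)$; its \emph{vertices} are the vectors $v$, $w$, $v+w$. It \emph{covers} $v$ if it contains chains from $v$ such that no nonzero quadratic form on $\DD_v/\DD_v^{>2(v^2+2)}$ vanishes on all their spaces $W(\ww)$. These spaces then span that quotient. By Proposition \ref{prop:dense}, every $v$ is covered by some diagram.

Choose diagrams $\mathcal D_1\subset\mathcal D_2\subset\mathcal D_3$ such that:
\begin{itemize}
\item $\mathcal D_1$ covers $v_0$;
\item for each vertex $v$ of $\mathcal D_1$, the diagram $\mathcal D_2$ contains a pair $(v,w)$ with $\pair{v,w}>0$ (see Lemma \ref{lem:arith});
\item $\mathcal D_3$ covers every vertex of $\mathcal D_2$.
\end{itemize}
These choices depend only on $(\Pi,v_0)$. Let $\Sigma$ be the set of vertices of $\mathcal D_3$. Only now do we choose $A$ and $\cA$.

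\subsection*{Step 1: the correspondences are constant}
Choose markings of the $\h(X_w)^{\Gamma_w}$, $w\in\Sigma$. Consider the $\g$-modules
$$\mathfrak e=\bigoplus_{w\in\Sigma}\End H_w,\qquad
\mathfrak t=\mathfrak e\oplus\bigoplus_{(v,w)\in\mathcal D_3}\Hom\bigl(H^*(M_{v+w}),H^*(M_v)\otimes H^*(M_w)\bigr).$$
The Lie superalgebra $\mathfrak e$ acts on $\mathfrak t$. By \eqref{eq:u1}, multiplication by $\pair{\gamma,\uu_1}$ has the form $L_\gamma+\phi_\gamma$, with $\phi_\gamma\in\mathfrak e\otimes\m$. The involutions $\iota$ and the $\sT_{v,w}$ form an element $\sT\in(\mathfrak t\otimes\sR)^G$ of degree zero, and
\begin{equation}\label{eq:inv}
(L_\gamma+\phi_\gamma)\,\sT=0 .
\end{equation}
The reduction $\sT^0$ has degree zero and is killed by the $L_\gamma$, so it is $\g$-invariant. Hence we can write $\mathfrak t=\mathfrak e\sT^0\oplus\mathfrak c$ as $\g$-modules.

As in Luna's slice theorem, we change the markings so that $c:=\sT-\sT^0$ lies in $\mathfrak c\otimes\m$. Let $\sR'=\C\oplus\m'$ be generated by the coefficients of $\sT$. If the component of $c$ along $\mathfrak e\sT^0$ has coefficients in $\m'^k$, it equals $\delta\sT^0$ for some $\delta\in(\mathfrak e\otimes\m'^k)^G$ of degree zero. Changing the markings by $1-\delta$ moves this component into $\m'^{k+1}$. The process stops, by Lemma \ref{lem:nak}$(ii)$.

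Now project \eqref{eq:inv} to $\mathfrak c\otimes \sR$. The term $\phi_\gamma\sT^0$ disappears, so $L_\gamma c$ is the projection of $-\phi_\gamma c$. Lemma \ref{lem:van}$(i)$, with $k=0$, gives $c=0$. So $\sT$ is constant, and \eqref{eq:inv} becomes
$$\phi_\gamma\in\mathfrak d\otimes\m,\qquad\text{where}\quad\mathfrak d:=\{\delta\in\mathfrak e\mid\delta\sT^0=0\}.$$

\subsection*{Step 2: $\mathfrak d$ acts by scalars on $H_v$ for each vertex $v$ of $\mathcal D_2$}
Let $\delta\in\mathfrak d$ have degree zero. It commutes with $\cC$. For every $w\in\Sigma$, both the unit of $H^*(M_w)$ and the restriction to a point are eigenvectors of $\delta$. By Lemma \ref{lem:hecke}, for a pair in $\mathcal D_3$ the operator $V_w$ descends to cohomology, and $\delta V_w-V_w\delta$ is a multiple of $V_w$.

By induction along a chain $\ww$ of $\mathcal D_3$, the operator $\delta$ acts by a scalar on the image of $W(\ww)$ in $H^*(M_v)$. So the quadratic map $x\mapsto x\wedge\delta x$ vanishes on all these images. Since $v$ is covered, it vanishes identically, and $\delta$ is a scalar on $H_v$.

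The image of $\mathfrak d$ in $\End(H_v)/\C$ is thus a $\g$-module with nothing in degree zero. It has nothing in odd degree either, because $\mathfrak d$ commutes with $\iota$, which acts by $(-1)^{\deg}$. Hence it is zero. We conclude that $\phi_\gamma$ acts on $H_v\otimes\sR$ as $\pair{\gamma,x_v}$, for some $x_v\in T\otimes\sR_2$.

\subsection*{Step 3: a zero-cycle and a divisor}
Let $v$ be a vertex of $\mathcal D_2$. The constant projection $\epsilon_v\colon H_v\otimes\sR\to H^0\otimes\sR$ is a morphism $\h(X_v)^{\Gamma_v}\to\mathbf 1$. In other words, it is a zero-cycle of degree one on $X_v$. We claim that
\begin{equation}\label{eq:eps}
\epsilon_v(f(\uu))=f(v+x_v)\qquad(f\in\DD_v),
\end{equation}
where $x_v$ is placed in degree one. Indeed, by Step 2 we have $\epsilon_v(\pair{\gamma,\uu_1}y)=\pair{\gamma,x_v}\epsilon_v(y)$ for $\gamma\in T$ and all $y$. The other generators of $\DD_v$ vanish at each point of $X_v$. This follows from \eqref{eq:u1} in degree $\frac12$, from $\sR_2^G=0$ for the component of $\bar\uu_1$ along $\Pi$, and from Lemma \ref{lem:u}$(e)$ in higher degrees.

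Let $\check v$ be the rotation of $v$ by a right angle in $\Pi_{\mathbf R}$, and put $\ell=\pair{\check v,u_1}\in\DD_v$. Multiplication by $\ell(\uu)|_{X_v}$ commutes with the $L_\gamma$, by Step 2. By Lemma \ref{lem:van}$(ii)$, its non-constant part lies in $(\End H_v)_1\otimes\sR_1$. This part also commutes with $\iota$, so it is zero. The unit is constant, since $\CH^0$ is a line. By \eqref{eq:u1}, all powers $\ell(\uu)^j\in\sH(M_v)$ are therefore constant.

\subsection*{Step 4: $x_v=0$ for each vertex $v$ of $\mathcal D_1$}
Take $(v,w)\in\mathcal D_2$ with $k=\pair{v,w}>0$. Apply $\sT_{v,w}$ to $\ell(\uu)^j\in\sH(M_{v+w})$. Then apply $\epsilon_w$ on $M_w$, and $\epsilon_v$ on the factor $H_v$. The result is a constant element of $H^*(J)\otimes\sR$. By Lemma \ref{lem:hecke} and \eqref{eq:eps}, it equals
$$\Res\frac{(\kappa z+\omega)^j}{c_z\bigl(w+x_w,\;e^\xi(v+x_v)\bigr)},$$
where $\kappa\in\C^*$ and $\omega\in H^2(J)$ do not depend on $j$.

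As this holds for all $j\geq0$, and $k>0$, the series $c_z$ is constant. So is the Chern character $\pair{w-x_w,e^\xi(v+x_v)}$. Its component in $H^2(J)\otimes\sR_2$ gives
$$\pair{w,\xi^2x_v}=\pair{x_w,\xi^2v}.$$
The coefficients of $\xi^2$ span $\so(\Lambda^{\rm ev})$, so $w\wedge x_v=x_w\wedge v$. Since $v,w$ are independent and $x_v,x_w\in T\otimes\sR$, we get $x_v=0$.

\subsection*{Step 5: conclusion}
Let $(v,w)\in\mathcal D_1$. By Step 4, \eqref{eq:eps} and Lemma \ref{lem:hecke}, the constant operator $(1\otimes\epsilon_w)\sT_{v,w}$ sends $f(\uu)$ to $(V_wf)(\uu)$. The unit and the action of $\cC$ are constant too. So $f(\uu)$ is constant for $f\in W(\ww)$, for every chain $\ww$ of $\mathcal D_1$ from $v_0$.

Since $\mathcal D_1$ covers $v_0$, the class $f(\uu)$ is constant for all $f\in\DD_{v_0}$ of degree at most $2\dim M_{v_0}$. The elements of degree at most $\dim M_{v_0}$ surject onto cohomology, so the product of $\sH(M_{v_0})$ is constant. So is $\ch(T_{M_{v_0}})=2+\pair{\uu^\vee,\uu}$. Restricting to $X_{v_0}$, whose normal bundle is trivial, proves Proposition \ref{prop:inv}.

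\section{The proof of Proposition \ref{prop:dense}}\label{sect:dense}

The admissible vectors $w$ are large, but they are Zariski dense. We will therefore be able to let $w$ tend to zero, where the operators $V_w$ reduce to multiplications.

\begin{lemma}\label{lem:arith}
Let $v\in\Pi$ be primitive and $k_0\in\Z$. There is a set of vectors $w$, Zariski dense in $\Pi_\C$, such that $(v,w)$ is admissible, $\pair{v,w}>k_0$, and infinitely many admissible pairs $(v+w,w')$ satisfy $\pair{v+w,w'}=-\pair{v,w}$.
\end{lemma}
\begin{proof}
Let $b$ be the bilinear form divided by the g.c.d.\ of its values, and $D$ its determinant. Modulo a prime $p\mid D$, the form $b$ has rank one. So we can choose a class of vectors $w$ modulo $2D$ such that:
\begin{itemize}
\item for $p\mid D$, neither $w$ nor $b(v+w,v+w)$ is divisible by $p$;
\item if $D$ is odd, then $b(v,w)$ is odd and $w\not\equiv v$ modulo $2$.
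\end{itemize}
Fix a large value $k$ of $b(v,w)$ on this class. The corresponding $w$ form an arithmetic progression on a line. A prime $p\nmid2D$ can divide $w$ or $v+w$ only if it divides $k(k+b(v,v))$, and this excludes at most two residues modulo $p\geq3$. So infinitely many of these $w$ are admissible. As $k$ varies, they are Zariski dense.

For $v'=v+w$ we have $b(v',\Pi)=\Z$, and one of $k$ and $b(v',v')$ is odd. We may assume that $b(v',v')>k$. Choose a basis $e,\nu$ with $b(v',e)=1$ and $b(v',\nu)=0$. Then
$$w'=-ke+t\nu\quad\text{and}\quad v'+w'=(b(v',v')-k)e+(t+t_0)\nu$$
are both primitive for all $t$ in some arithmetic progression, because the two coefficients of $e$ are not both even.
\end{proof}

We now let $u_0=v$ vary in $\Pi_\C$. A \emph{section} is a polynomial function of $u_0,u_{1/2},u_1,\dots$ and $1/\pair{u_0,u_0}$ which is invariant under twists. Examples are the components of $\bar u$, and
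$$\ell_j=\pair{\check u_0,\bar u_j}\quad(j=1,2,\dots),\qquad\ell=\ell_1 .$$
An $s$-tuple $\ff$ of sections is \emph{reachable} if, for every primitive $v\in\Pi$, its value at $v$ lies in the closure of $\bigcup_\ww W(\ww)^s$ in $\DD_v^s$. The section $1$ is reachable. From a reachable tuple we get others by forming linear combinations of its entries with coefficients in $\cC$. If $\ff$ is reachable and $(v,w)$ is admissible, then $V_w\ff$ lies in the closure at $v$.

Call a section $g$ a \emph{multiplier} if $(\ff,g\ff)$ is reachable whenever $\ff$ is. The multipliers form an algebra. It is stable under the $Q_a$, and it contains the functions of $u_0$ and $u_{1/2}$. It suffices to prove that every section is a multiplier.

After the substitution $z\mapsto-z$, the definition of $V_w$ reads
\begin{equation}\label{eq:vertex}
\begin{gathered}
V_wf=\pm\Res z^{-k}\,\Omega_w(z)\,f(u+e^zw),\\
\Omega_w(z)=\exp\sum_{i\geq1}(i-1)!\,\pair{w,u_i}z^{-i},\qquad k=\pair{v,w}.
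\end{gathered}
\end{equation}

\subsection*{Step 1: $\ell$ is a multiplier}
Let $\ff$ be reachable, of degree at most $m$, and fix $v$. Consider chains $(w,w')$ from $v$ which lie on the irreducible quadric
$$\pair{v,w}+\pair{v+w,w'}=0 .$$
Put $k=\pair{v,w}$ and $c=\pair{w,w'}$. By Lemma \ref{lem:arith}, the chains with $k>m+1$ and $\binom{c+k-1}{k}\neq0$ are Zariski dense in the quadric.

Substituting $u+e^zw$ for $u$ multiplies $\Omega_{w'}(z')$ by $(1-z/z')^{-c}$. So \eqref{eq:vertex} gives
$$V_wV_{w'}\ff=\pm\binom{c+k-1}{k}\sum_{|i|\leq m+1}b_i\Phi_i .$$
Here $\Phi_i$ is the coefficient of $z^{-1-i}z'^{\,i-1}$ in $\Omega_w(z)\Omega_{w'}(z')\,\ff(u+e^zw+e^{z'}w')$, and for $i\geq0$
$$b_i=\prod_{l=1}^{i}\frac{c+k+l-1}{k+l},\qquad b_{-i}=\prod_{l=0}^{i-1}\frac{k-l}{c+k-1-l}.$$
The sum $\sum b_i\Phi_i$ is a rational map from the quadric to a finite dimensional subspace of $\DD_v^s$, regular at the origin. Its values on a dense set lie in the closure of $\bigcup W(\ww)^s$, so all its values do.

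Restrict it to the curve $w=t\check v$, $w'=t\check v-t^2v$, on which $k=0$ and $c=t^2v^2$. For $i\neq0$ we have $b_i=O(t^2)$ and $\Phi_i=O(t)$, while $\Phi_0=t^2\ell^2\ff+O(t^3)$. Dividing by $t^2$ and letting $t\to0$, we see that $\ell^2\ff$ is reachable.

Consequently any finite family of operators in the span of $\cC\ell^2\cC$, applied to $\ff$, gives a reachable tuple. The scalars $Q_aQ_b\ell=\pm\pair{\check v,ab\,v}$ form a nondegenerate alternating form on $H_1(J)$. So some fourfold commutator of $\ell^2$ with the $Q_a$ is a nonzero scalar. Some double commutator is a nonzero multiple of $\ell$, plus an element of $\cC$. Thus the span contains $1$ and $\ell$, and $\ell$ is a multiplier.

\subsection*{Step 2: every $\ell_j$ is a multiplier}
We compute with $u=\bar u$. For $w=av+t\check v$ we have
$$\ell(u+e^zw)=tv^2(z+\kappa\ell),\qquad\kappa=\frac{1+a}{tv^2}.$$
Let $(v,w)$ be admissible, with $k>0$, and fix $r$. By Step 1, the tuple $(\ell^{k+i}\ff)_{0\leq i\leq r}$ is reachable. Up to nonzero scalars, $V_w$ sends it to the tuple
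$$\Res z^i(1+\kappa\ell/z)^{k+i}\,\Omega_w(z)\,\ff(u+e^zw),\qquad0\leq i\leq r.$$
This has bounded degree and is a rational function of $w$. By Lemma \ref{lem:arith} we may specialize to $w=t\check v$, where $k=0$, for any $t\neq0,\pm\sqrt{-1}$. Letting $v$ vary, we obtain a reachable tuple of sections. Since $\ell$ is a multiplier, we may then replace $(z+\kappa\ell)^i$ by $z^i$. Finally,
$$\lim_{t\to0}\,t^{-1}\Res z^i\,\Omega_{t\check v}(z)\,\ff(u+e^zt\check v)=i!\,\ell_{i+1}\ff .$$
So $(\ell_1\ff,\dots,\ell_{r+1}\ff)$ is reachable whenever $\ff$ is. As $1$ lies in the span of $\cC\ell_1\cC$, each $\ell_j$ is a multiplier.

\subsection*{Step 3: conclusion}
We have $Q_a\bar u_i=a\cdot\bar u_{i-1/2}+\theta_a\bar u_{i-1}$, where $\theta_a$ is linear in $u_{1/2}$. Clifford multiplication on the non-isotropic vector $\check v$ maps $H_1(J)$ onto $\Lambda^{\rm odd}$. So the sections $Q_a\ell_j$ show that all components of $\bar u_{j-1/2}$ are multipliers. Applying the $Q_a$ once more, we get all components of the $\bar u_j$. This proves Proposition \ref{prop:dense}.

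\section{The proof of Proposition \ref{prop:ab}}\label{sect:ab}

Tautological classes do not see the non-invariant part of $\h(X)$. We reach it by a Fourier transform, which relates it to fixed loci in a second variety.

\begin{lemma}\label{lem:fixed}
Let $Y$ be projective of $\mathrm{Kum}^n$-type and $g\in\Gamma$. Then $\h(Y^g)^\Gamma\in\cM(J^3(Y))$.
\end{lemma}
\begin{proof}
By specialization we may assume that $Y=X_{v_0}$, so that $g\in J$. Let $d$ be its order. A component $Y_1$ of $Y^g$ is simply connected, of dimension $2N/d-2$: over $0\in B$ it is a fibre of the summation map of $(A/g)^{[N/d]}$. The map $J\times Y_1\to M_{v_0}^g$ is \'etale.

The $g$-linearizations of the objects form a $\mu_d$-torsor over $J\times Y_1$, necessarily of the form $J'\times Y_1$. The cover $J'$ is connected, since over $0\in B$ its restriction to $\hat A$ is the dual of $A\to A/g$. So $J'\to J$ is an isogeny.

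Now $g$ acts on the complex $\RHom(E,jE')$ over $Y_1\times J'\times Y_1$. The deck transformations of $J'$ permute its $d$ eigen-summands transitively. They are torsion translations, so they act trivially on Chow groups. The invariant summand $\mathscr E$ therefore has Chern character $-\frac1d\pair{\uu^\vee,e^\xi\uu'}$, up to twist.

Its cohomology jumps where the two linearized objects are isomorphic. This locus is the union of the graphs of the elements of $\Gamma$ preserving $Y_1$, each placed over one point of $J'$. Apply Theorem \ref{thm:markman} to $\mathscr E$, with $m=2N/d+2$, and push forward to $Y_1\times Y_1$. We find that the sum of these graphs comes from $\DD_{v_0}\otimes\DD_{v_0}$. So it factors through an object of $\cM(J)$.
\end{proof}

By Lemma \ref{lem:special} and specialization, we may assume that $X$ is a small, very general polarized deformation of $K=K_n(A)$. Let $\hat K=K_n(\hat A)$, with its action of $\Gamma=\hat A[N]$. Let $A_0^N\subset A^N$ be the kernel of the sum. Its dual is $\hat A^N_0/\Gamma$. The Fourier transform and the McKay correspondence \cite{BKR,Ha} give an equivalence
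$$D^b(K)\simeq D^b_{\mathfrak S_N}(A_0^N)\simeq D^b_{\mathfrak S_N}(\hat A^N_0/\Gamma)\simeq D^b([\hat K/\Gamma]).$$
Since isospectral Hilbert schemes are finite and flat over Hilbert schemes \cite{Ha}, its kernel is a $\Gamma$-equivariant vector bundle $\mathscr K$ on $K\times\hat K$. Closely related kernels are used in \cite{Mag}, and are deformed in \cite{DWZ}.

\subsection*{Deforming the kernel}
The equivariant groups $\Ext^i(\mathscr K,\mathscr K)=HH^i(K)$ have dimension $0$ for $i=1$ and $7$ for $i=2$. The traceless part of $\Ext^2$ thus has dimension $5$. Moreover $HH^2(\hat K)$ injects into $\Ext^2$, being a summand of $HH^2([\hat K/\Gamma])$.

Suppose that the obstruction attached to $\kappa\in H^1(T_{\hat K})$ is a scalar class $\alpha+\hat\alpha$, with $\alpha\in H^2(\mathscr O_K)$ and $\hat\alpha\in H^2(\mathscr O_{\hat K})$. Restricting to $K\times\{y\}$ gives $\alpha=0$. Injectivity then gives $\kappa=0$. So $H^1(T_{\hat K})$ maps isomorphically onto the obstruction space of $\mathbf P(\mathscr K)$. By Kuranishi theory and the implicit function theorem, there is a small deformation $Y$ of $\hat K$ such that $\mathbf P(\mathscr K)$ extends equivariantly to $X\times Y$.

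We check that $Y$ is projective. Away from the exceptional divisors, $\mathscr K$ pulls back to the sum of the $\mathfrak S_N$-conjugates of the Poincar\'e bundle. So the $(2,2)$ K\"unneth component of $c_2(\mathscr End\,\mathscr K)$ pairs $H^2(A)$ perfectly with $H^2(\hat A)$, and has rank at least $6$. It therefore embeds the transcendental Hodge structure of $X$ into $H^2(Y,\Q)$. That Hodge structure is irreducible with only scalar endomorphisms, so the embedding is a similarity. Its image has signature $(2,4)$. The orthogonal line is a positive class of type $(1,1)$, so $Y$ is projective \cite{Hu}. As $H^3$ is the spin representation on both sides, $J^3(Y)$ is isogenous to $J^3(X)$.

\subsection*{Decomposing the diagonal}
Let $X'\to X$ and $Y'\to Y$ be the restrictions of the projective bundle to $X\times\{y\}$ and $\{x\}\times Y$. Since $X$ is simply connected, the equivariant Brauer class is the sum of its restrictions to the two factors. So on $X'\times Y'$ the projective bundle comes from an equivariant vector bundle $\mathscr K'$.

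Full faithfulness is an open condition. Hence the $\Gamma$-invariant part of the convolution of $\mathscr K'$ with its dual, taken along $Y'$, is a shifted line bundle on $X'\times_XX'$. By the Lefschetz--Riemann--Roch formula, its Chern character is a sum over $g\in\Gamma$ of compositions of correspondences through $Y'^g$. These correspondences are $\Gamma$-invariant, because $\Gamma$ is abelian.

Take the term of lowest degree, cut it by powers of relatively ample classes, and push it to $X\times X$. We find that the identity of $\h(X)$ factors through a sum of Tate twists of the $\h(Y'^g)^\Gamma$. Each $Y'^g$ is a union of projective bundles over components of $Y^g$, indexed by the eigenvalues of $g$. The action of $\Gamma$ preserves this indexing, as it does over $\hat K$. So $\h(Y'^g)^\Gamma$ is a sum of Tate twists of summands of $\h(Y^g)^\Gamma$. Lemma \ref{lem:fixed} now gives $\h(X)\in\cM(J^3(X))$. This proves Proposition \ref{prop:ab}, and completes the proof of Theorem \ref{thm:main}.

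\end{document}
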